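\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim}{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\e}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\begin{document}
\title[An HI space failing the invariant subspace property]{An operator without invariant subspaces\\ on a hereditarily indecomposable space}
\author{Claude}
\date{Autonomous unpublished manuscript}

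\begin{abstract}
We construct a hereditarily indecomposable Banach space, real or complex, carrying a strictly singular quasinilpotent operator with no non-trivial closed invariant subspace. The operator comes from a general criterion, which also shows that every separable non-reflexive Banach space isomorphic to its square admits an operator without invariant subspaces.
\end{abstract}
\maketitle

\section*{Introduction}

Hereditarily indecomposable (HI) Banach spaces, those in which no two infinite-dimensional closed subspaces form a topological direct sum, were discovered by W.T.~Gowers and B.~Maurey \cite{GM}. On a complex HI space every operator differs from a scalar by a strictly singular operator. This made the class a natural place to look for positive answers to the invariant subspace problem, and such answers were found. S.A.~Argyros and R.~Haydon \cite{AH} built an HI space on which every operator is scalar plus compact, and hence has an invariant subspace. S.A.~Argyros and P.~Motakis \cite{AM1} built a reflexive HI space in which the same conclusion holds for all operators on all infinite-dimensional subspaces. Further examples are given in \cite{ABM,AM2,T}.

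Operators without invariant subspaces were first constructed by P.~Enflo \cite{E} and C.J.~Read \cite{R1}. Read went on to produce them on $\ell_1$, on $c_0$ and on the $\ell_2$-sum of James spaces \cite{R2,R3}, and to make them quasinilpotent \cite{R4}. S.~Grivaux and M.~Roginskaya \cite{GR} extended his method to $\ell_p$-sums and $c_0$-sums of copies of a non-reflexive space with a basis. Motivated by \cite{GM}, Read \cite{R5} also found a strictly singular example, acting on an $\ell_2$-sum of James-type spaces. So strict singularity alone does not produce invariant subspaces. This left open whether every operator on an HI space has a non-trivial invariant subspace, and to our knowledge no counterexample was known on any HI space. (The recent preprint \cite{O} settles a different question, the hyperinvariant subspace problem on Hilbert space.)

In this paper we answer the question in the negative, for real and for complex scalars (Theorem~\ref{main}). We first show that a separable Banach space has a quasinilpotent operator without invariant subspaces whenever it carries a \emph{ladder}. This is a sequence of operators whose products vanish unless the indices are consecutive, and which has arbitrarily long products that are not weakly compact (Theorem~\ref{criterion}). No basis, approximation property or decomposition of the space is assumed. In particular, the criterion covers every separable non-reflexive space isomorphic to its square. We then build an HI space with a ladder. This space is not reflexive, and we do not decide the question for the Gowers--Maurey space itself.

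The ladder is obtained from the method of A.~Manoussakis and A.~Pelczar-Barwacz \cite{MP} for constructing strictly singular non-compact operators on HI spaces, which develops ideas of \cite{AS,Ga,ADT}. Their operators have the form $x\mapsto\sum_k f_k(x)e_k$, where $(f_k)$ is close to the basis of $c_0$ along a sequence of scales. At each scale, sums of very many $f_k$ obey a bound which is tiny compared with the number of terms. Boundedness follows by splitting a norming functional according to the size of its coefficients and treating each part at the matching scale. Strict singularity follows from a theorem of Pe{\l}czy\'nski and Semadeni.

We change this scheme in two ways. We count intervals instead of single terms, as in the James space, so that the operators are not weakly compact. We also iterate, so that the functionals defining one operator read the output of the next. In \cite{MP} the estimate for $(f_k)$ is derived inside a given space from a fixed infinite tree. We are free to choose the space, and we put the estimate into a ground set, in the manner of \cite{AT,AAT}.

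The proof of the criterion owes its outline to Read. The operator is a limit of nilpotent ones, orbits return close to prescribed vectors, and the more accurate returns come first. What is new is that the returns are stored in the bidual. This removes the need for coordinates and makes the argument available in a space with very few projections.

The first section fixes notation, and the second proves the criterion. The third section defines the space, and the fourth shows that it is HI. In the last section we construct the ladder and deduce the main theorem.

\section{Preliminaries}

The scalar field $\K$ is $\mathbb R$ or $\mathbb C$, and $\LL(X)$ is the algebra of bounded operators on $X$. We call $T\in\LL(X)$ \emph{transitive} if its only closed invariant subspaces are $\{0\}$ and $X$. Equivalently, $\K[T]x=\{p(T)x: p\text{ a polynomial}\}$ is dense for every $x\ne0$.

We regard $X$ as a subspace of $X^{**}$, use the same letter for an operator and its second adjoint, and write $\phi(\xi)$ for the action of $\phi\in X^*$ on $\xi\in X^{**}$. Thus $A$ is weakly compact if and only if $AX^{**}\subset X$. We write $\phi A$ for $\phi\circ A$, and $v\otimes\phi$ for the operator $x\mapsto\phi(x)v$.

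\begin{fact}\label{helly}
Let $E\subset X$ and $\Psi\subset X^*$ be finite-dimensional subspaces.
\begin{enumerate}
\item For $z\in X^{**}$ there is $v\in X$ with $\norm v\le2\norm z$ and $\psi(v)=\psi(z)$ for all $\psi\in\Psi$.
\item For $\tau\in X^{**}\setminus X$ there is $\psi\in X^*$ vanishing on $E$, with $\psi(\tau)=1$ and $\norm\psi\le2/\dist(\tau,X)$.
\end{enumerate}
\end{fact}

Part (1) is Helly's theorem. Part (2) holds because the norm of $\tau$ on $E^\perp$ equals $\dist(\tau,E)$.

The \emph{range} of $x\in c_{00}$ is the smallest interval containing its support, and $x<y$ means that the range of $x$ precedes that of $y$. For an interval $I$, the restriction of $x$ to $I$ is denoted by $Ix$. The same notation applies to functionals. Vectors chosen in a block subspace are always finitely supported. A space with a basis is HI provided that for any block subspaces $Y,Z$ and any $\e>0$ there are $y\in Y$ and $z\in Z$ with $\norm{y-z}<\e\norm{y+z}$.

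\begin{fact}[\cite{PS}]\label{ps}
If $\Omega$ is a countable compact space, then every infinite-dimensional closed subspace of $C(\Omega)$ contains an isomorphic copy of $c_0$.
\end{fact}

\section{An operator without invariant subspaces in a general situation}

\begin{definition}
A \emph{ladder} on $X$ is a sequence $(U_i)_{i\ge1}\subset\LL(X)$ such that
\begin{enumerate}
\item[(L1)] $U_iU_j=0$ whenever $j\ne i+1$;
\item[(L2)] for every $p$ there are arbitrarily large $i$ such that $U_iU_{i+1}\cdots U_{i+p}$ is not weakly compact.
\end{enumerate}
\end{definition}

\begin{theorem}\label{criterion}
Let $X$ be a separable Banach space with a ladder $(U_i)$. Then there is a transitive quasinilpotent operator on $X$. It belongs to the closed ideal generated by the $U_i$ and the finite rank operators.
\end{theorem}

We fix $X$ and $(U_i)$. A \emph{segment} is a tuple $(V_0,\dots,V_p)$ such that $V_0\cdots V_p$ is not weakly compact and, for some $i$,
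\[
V_l\in U_{i+l}\LL(X)\cap\LL(X)U_{i+l},\qquad 0\le l\le p.
\]
By (L1), $V_lV_{l'}=0$ unless $l'=l+1$. Two segments are \emph{orthogonal} if $VV'=V'V=0$ for every member $V$ of the first and every member $V'$ of the second.

\begin{lemma}\label{fresh}
Suppose we are given finitely many segments, finite-dimensional subspaces $E\subset X$ and $\Psi\subset X^*$, and $p\ge1$. Then there is a segment $(V_0,\dots,V_p)$, orthogonal to the given ones, with $V_lE=0$ and $\Psi V_l=0$ for all $l$. Its members may be taken of arbitrarily small norm.
\end{lemma}

\begin{proof}
Take $i$ as in (L2), with $i-1$ larger than all indices used by the given segments. Fix $l$ and put $U=U_{i+l}$. Choose $v_k\in E$ such that $(Uv_k)$ is a basis of $UE$, and functionals $\omega_k$ biorthogonal to this basis. Then
\[
U'=U-U\Big(\sum_k v_k\otimes\omega_k\Big)U
\]
vanishes on $E$. Next choose $\psi_k\in\Psi$ such that $(\psi_kU')$ is a basis of $\Psi U'$, and vectors $v_k'\in X$ biorthogonal to it. Put
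\[
V_l=U'-U'\Big(\sum_k v_k'\otimes\psi_k\Big)U'.
\]
Then $V_lE=0$, $\Psi V_l=0$ and $V_l\in U\LL(X)\cap\LL(X)U$. Since $V_l-U$ has finite rank, $V_0\cdots V_p$ is not weakly compact. Orthogonality follows from (L1). Finally, the $V_l$ may be multiplied by any positive number.
\end{proof}

A \emph{stage} consists of a nilpotent operator $R$, finite-dimensional subspaces $E\subset X$ and $\Psi\subset X^*$, and a finite family of pairwise orthogonal segments, such that
\begin{itemize}
\item $RE\subset E$ and $\Psi R\subset\Psi$;
\item $R$ is a finite sum of members of these segments and of operators $v\otimes\psi$ with $v\in E$, $\psi\in\Psi$.
\end{itemize}
We denote it by $(R,E,\Psi)$. To \emph{adjoin} a vector $v$ to $E$ means to replace $E$ by $E+\spn\{R^lv:l\ge0\}$, and similarly for $\Psi$. As $R$ is nilpotent, the result is again a stage. A segment given by Lemma~\ref{fresh} for the data of a stage is called \emph{fresh}. Its members satisfy $RV_l=V_lR=0$.

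We shall pass from stage to stage by two kinds of small perturbations. The first creates a finite orbit in $X^{**}$ which starts near a given vector.

\begin{lemma}\label{string}
Let $(R,E,\Psi)$ be a stage, $y\in E$ and $\e>0$. Choose $p\ge2$ with $R^p=0$. There are a fresh segment $(V_0,\dots,V_p)$ and vectors $z_j\in V_{p-j}X^{**}$, $0\le j<p$, with the following properties, where $S=V_1+\dots+V_{p-1}$.
\begin{enumerate}
\item $\norm S\le\e$, and $(R+S,E,\Psi)$ is a stage once the new segment is added to the family.
\item The vectors $\xi_j=R^jy+z_j$ satisfy $\norm{\xi_0-y}\le\e$ and $(R+S)\xi_j=\xi_{j+1}$ for $j<p$, where $\xi_p=0$.
\item There is $C$ such that for every finite-dimensional $E'\subset X$ one can find $\chi_0,\dots,\chi_{p-1}\in X^*$ of norm at most $C$ which vanish on $E'$, are biorthogonal to $(z_j)$, and satisfy $\chi_jV'=0$ for every member $V'$ of every segment orthogonal to $(V_l)$.
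\end{enumerate}
\end{lemma}

\begin{proof}
Take a fresh segment with $\norm S\le\e$. We have $S^p=0$, $RS=SR=0$, $SE=0$ and $\Psi S=0$, which gives (1).

Choose $\zeta\in X^{**}$ with $\tau=V_0\cdots V_p\zeta\notin X$ and $\norm{V_p\zeta}\le\e$. Put $z_j=V_{p-j}\cdots V_p\zeta$. Then $Rz_j=0$, $Sz_j=z_{j+1}$ for $j<p-1$, and $Sz_{p-1}=0$. Also $SR^jy=0$. This gives (2).

For (3), use Fact~\ref{helly}(2) to find $\psi$ with $\psi(\tau)=1$ and $\norm\psi\le2/\dist(\tau,X)$ which vanishes on all the spaces $V_0\cdots V_lE'$, $l<p$. Put $\chi_j=\psi V_0\cdots V_{p-1-j}$. Since $V_{p-1-j}V_{p-j'}=0$ for $j\ne j'$, these functionals are as required.
\end{proof}

We call $(\xi_j)$ a \emph{string}. For $j\geq p$ we put $\xi_j=0$. The spaces $E$ and $\Psi$ and the family of segments will only grow, and $\xi_j\in E+V_{p-j}X^{**}$. Hence
\begin{equation}\label{kill}
\text{the members of a fresh segment vanish on all strings created earlier.}
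\end{equation}

The second perturbation leads every vector detected by a functional $\phi$ to a prescribed vector $w$.

\begin{lemma}\label{link}
Let $(R,E,\Psi)$ be a stage, $\phi\in\Psi$ and $w\in E$. Assume that $\phi$ vanishes on all strings created so far and that $\phi(R^lw)=0$ for all $l\ge0$. Then there are a finite rank operator $B$ of arbitrarily small norm and a stage $(R+B,E',\Psi')$ such that
\begin{enumerate}
\item $\Psi'\supset\Psi$, and $E'$ is spanned by $E$ and vectors annihilated by $\Psi$;
\item $B$ vanishes on all strings created so far;
\item for all $\delta,\e>0$ there is $\theta>0$ such that
\[
\norm{T-R-B}\le\theta,\quad \norm x=1,\quad |\phi(x)|\ge\delta
\quad\Longrightarrow\quad \dist(w,\K[T]x)<\e .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R^L=0$ and take a fresh segment $(V_0,V_1)$. Since $V_0V_1$ has infinite rank, there are $v_j\in X$ and $\psi_j\in X^*$, $1\le j\le L$, such that $a_j=V_1v_j$ and $b_j=\psi_jV_0$ are biorthogonal. We have $Ra_j=0$ and $b_jR=0$, and $\Psi$ annihilates each $a_j$. Each $b_j$ vanishes on $E$ and, by \eqref{kill}, on the strings. For a small $\eta>0$ put
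\[
B=\eta\Big(a_1\otimes\phi+\sum_{j<L}a_{j+1}\otimes b_j+w\otimes b_L\Big),\qquad Q=R+B,
\]
and let $E'=E+\spn(a_j)$, $\Psi'=\Psi+\spn(b_j)$. Then (1) and (2) hold, $QE'\subset E'$ and $\Psi'Q\subset\Psi'$. Moreover,
\[
Qa_j=\eta a_{j+1}\ \ (j<L),\qquad Qa_L=\eta w,\qquad QR^lw=R^{l+1}w.
\]
Thus $H=\K[Q]a_1$ is spanned by the $a_j$ and the $R^lw$, and $Q^{2L}H=0$. As $BX\subset H$, induction gives $(Q^k-R^k)X\subset H$ for all $k$. So $Q^LX\subset H$ and $Q$ is nilpotent. Hence $(Q,E',\Psi')$ is a stage.

We have $b_1Q=\eta\phi$ and $b_jQ=\eta b_{j-1}$ for $j>1$. Therefore
\begin{equation}\label{signal}
b_L(Q^Lx)=\eta^L\phi(x),\qquad x\in X.
\end{equation}
Let $v=q(Q)a_1\in H$ satisfy $b_L(v)\ne0$. Since $b_L(Q^ka_1)\ne0$ only for $k=L-1$, we can write $q(t)=t^kq_1(t)$ with $k\le L-1$ and $q_1(0)\ne0$. As $Q$ is nilpotent, $q_1(Q)$ is invertible in $\K[Q]$. Consequently $w=\eta^{-L}Q^La_1\in\K[Q]v$.

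The set $\{v\in H:\norm v\le\norm{Q^L},\ |b_L(v)|\ge\eta^L\delta\}$ is compact. So there is a finite set $\mathcal P$ of polynomials such that each of its elements $v$ satisfies $\norm{P(Q)v-w}<\e/2$ for some $P\in\mathcal P$. By \eqref{signal} this applies to $v=Q^Lx$ whenever $\norm x=1$ and $|\phi(x)|\ge\delta$. Choose $\theta$ so that $\norm{T-Q}\le\theta$ implies $\norm{P(T)T^L-P(Q)Q^L}<\e/2$ for all $P\in\mathcal P$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Fix a dense sequence $(y_n)$ in $X$ and a sequence $(\phi_l)$ in the unit ball of $X^*$ which separates the points of $X$. Start with $R=0$, $E=\spn\{y_1\}$ and $\Psi=\{0\}$. The construction proceeds in rounds $n=1,2,\dots$, each with finitely many perturbations. The letters $R,E,\Psi$ always refer to the current stage.

\smallskip
\emph{Beginning of round $n$.} The space $E$ already contains $y_1,\dots,y_n$. Adjoin $y_{n+1}$ to it. Apply Lemma~\ref{string} with $y=y_n$ to obtain a string $(\xi_{n,j})_{j<p_n}$ with $\norm{\xi_{n,0}-y_n}\le1/n$, and let $C_n$ be the constant from part (3) of that lemma. Put
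\[
J_n=\{(e,j):1\le e\le n,\ 0\le j<p_e\},\qquad
M_n=\sum_{(e,j)\in J_n}\norm{\xi_{e,j}},\qquad
\delta_n=\frac{2^{-n}}{1+M_n}.
\]

\emph{Step $(n,d)$.} These steps are performed for $d=n,n-1,\dots,1$, \emph{in this order}. By Lemma~\ref{string}(3), choose functionals $\chi^{n,d}_{e,j}$, $(e,j)\in J_n$, which vanish on the current $E$, satisfy $\norm{\chi^{n,d}_{e,j}}\le C_e$, and are biorthogonal to $(\xi_{e,j})_{(e,j)\in J_n}$. This is possible because different strings come from orthogonal segments. Adjoin these functionals and $\phi_1,\dots,\phi_n$ to $\Psi$. Let $\Phi_{n,d}\subset\Psi$ consist of
\begin{align}
&\phi_l-\sum_{(e,j)\in J_n}\phi_l(\xi_{e,j})\,\chi^{n,d}_{e,j}, && l\le n,\label{type1}\\
&\chi^{n-1,d}_{e,j}-\chi^{n,d}_{e,j}, && d<e\le n-1,\ j<p_e.\label{type2}
\end{align}
For each $\phi\in\Phi_{n,d}$ in turn, do the following. By Fact~\ref{helly}(1), applied to $\xi_{d,0}-y_d$, choose $w\in X$ with
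\begin{equation}\label{exit}
\norm{w-y_d}\le2/d,\qquad \psi(w)=\psi(\xi_{d,0})\ \text{ for all }\psi\in\Psi .
\end{equation}
Adjoin $w$ to $E$. Then apply Lemma~\ref{link} to $\phi$ and $w$, with $\delta=\delta_n$ and $\e=1/d$.

\smallskip
We check inductively that Lemma~\ref{link} is applicable. By \eqref{kill} and Lemma~\ref{link}(2), the relations $R\xi_{e,j}=\xi_{e,j+1}$ survive all perturbations made after the string is created. Since $\Psi R\subset\Psi$, \eqref{exit} gives
\begin{equation}\label{orbit}
\psi(R^lw)=\psi(\xi_{d,l}),\qquad \psi\in\Psi,\ l\ge0.
\end{equation}
So it suffices to know that $\Phi_{n,d}$ annihilates the first $n$ strings. For \eqref{type1} this follows from biorthogonality. For \eqref{type2} it follows from biorthogonality and the next claim, applied to round $n-1$.

\begin{claim}
If $d<e\le n$ and $j<p_e$, then $\chi=\chi^{n,d}_{e,j}$ vanishes on the string created in round $n+1$.
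\end{claim}

When $\chi$ is chosen it vanishes on $E$, and from then on it belongs to $\Psi$. During the rest of round $n$, the space $E$ is enlarged in two ways. The vectors added in Lemma~\ref{link} are annihilated by $\Psi$. The vectors $R^lw$ are added in steps $(n,d')$ with $d'\le d<e$, and for them $\chi(R^lw)=\chi(\xi_{d',l})=0$ by \eqref{orbit}. Thus $\chi$ still vanishes on $E$ at the end of round $n$. At that moment $E$ contains the $R$-orbit of $y_{n+1}$. The next string consists of vectors $R^ky_{n+1}+z_k$ with $z_k\in VX^{**}$ for a member $V$ of a fresh segment, and $\chi V=0$. This proves the Claim.

\smallskip
\emph{The operator.} Let $R_1,R_2,\dots$ be the operators produced by the successive perturbations. Once $R_k$ is defined, choose $\theta_k\in(0,1]$ so that every operator within $\theta_k$ of $R_k$ has spectral radius at most $1/k$. This is possible since $R_k$ is nilpotent. If $R_k$ comes from Lemma~\ref{link}, require also that $\theta_k$ be at most the number $\theta$ given there. The perturbations can be arbitrarily small, so we arrange that
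\[
\norm{R_{k+1}-R_k}\le2^{-k}\min(\theta_1,\dots,\theta_k).
\]
Then $T=\lim_kR_k$ exists and $\norm{T-R_k}\le\theta_k$ for all $k$. In particular $T$ is quasinilpotent. It lies in the stated ideal.

\smallskip
\emph{Transitivity.} Fix $d$ and $x\in X$ with $\norm x=1$. We show that
\begin{equation}\label{detected}
|\phi(x)|\ge\delta_n\quad\text{for some }n\ge d\text{ and some }\phi\in\Phi_{n,d}.
\end{equation}
For fixed $e$ and $j$, the functionals $\chi^{n,d}_{e,j}$ have norm at most $C_e$ and vanish on $y_1,\dots,y_n$. Hence
\begin{equation}\label{null}
\lim_{n\to\infty}\chi^{n,d}_{e,j}(x)=0.
\end{equation}
Suppose that \eqref{detected} fails. Summing the functionals \eqref{type2} over the rounds after $n$ and using \eqref{null}, we get
\[
|\chi^{n,d}_{e,j}(x)|\le\sum_{n'>n}\delta_{n'}\le\frac{2^{-n}}{1+M_n},\qquad d<e\le n.
\]
Now \eqref{type1} gives, for $n\ge\max(d,l)$,
\[
|\phi_l(x)|\le\delta_n+2^{-n}+\sum_{(e,j)\in J_d}\norm{\xi_{e,j}}\,|\chi^{n,d}_{e,j}(x)|.
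\]
By \eqref{null} the right-hand side tends to $0$ as $n\to\infty$. So $\phi_l(x)=0$ for all $l$, a contradiction.

By \eqref{detected}, \eqref{exit} and Lemma~\ref{link}(3) we have $\dist(y_d,\K[T]x)<3/d$. This holds for all $d$, and every tail of $(y_d)$ is dense. Hence $\K[T]x$ is dense in $X$.
\end{proof}

\begin{corollary}\label{square}
Let $X$ be a separable Banach space containing a complemented non-reflexive subspace $Z$ isomorphic to $Z\oplus Z$. Then $X$ admits a transitive quasinilpotent operator.
\end{corollary}

\begin{proof}
Take $A:Z\to X$ and $Q:X\to Z$ with $QA=\mathrm{Id}_Z$. Take also $D_0,D_1,P_0,P_1\in\LL(Z)$ with $P_aD_b=\delta_{ab}\mathrm{Id}_Z$. The operators $A_i=AD_1^iD_0$ and $Q_i=P_0P_1^iQ$ satisfy $Q_iA_j=\delta_{ij}\mathrm{Id}_Z$. Put $U_i=A_iQ_{i+1}$. Then (L1) holds. The identity of $Z$ factors through $U_i\cdots U_{i+p}=A_iQ_{i+p+1}$, which gives (L2).
\end{proof}

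In particular, $\ell_p(Z)$, $1\le p<\infty$, and $c_0(Z)$ admit transitive operators for every separable non-reflexive $Z$, whether or not $Z$ has a basis.

\section{Mixed Tsirelson spaces over a ground set -- basic facts}

We fix the parameters
\[
m_j=2^{2^j},\qquad n_0=2,\qquad n_j=m_j^2\,n_{j-1}^{m_j}\qquad(j\ge1).
\]
Thus $m_1=4$ and $m_{j+1}=m_j^2$. For $i\ge1$ and $s\ge0$ define
\begin{equation}\label{r}
r(1,s)=1,\qquad r(i+1,s)=4\,n_{s+1}\,r(i,2s).
\end{equation}
Each $r(i,\cdot)$ is non-decreasing.

Let $\nu(i,k)=2^{i-1}(2k-1)$, so that the sets $N_i=\{\nu(i,k):k\in\N\}$ partition $\N$. For $\lambda\in c_{00}$ put
\[
\lambda^{[i]}=\sum_k\lambda(k)\,e^*_{\nu(i,k)}.
\]
A \emph{step sequence of order $r$} is a linear combination of the indicators of at most $r$ disjoint finite intervals.

\begin{definition}
For $i\ge1$ and $s\ge0$, let $G_{i,s}$ consist of the functionals $2^{-s}\lambda^{[i]}$, where $\lambda$ is a step sequence of order $r(i,s)$ with values in $\{-1,0,1\}$. The \emph{ground set} is $G=\bigcup_{i,s}G_{i,s}$, and $\norm x_G=\sup_{g\in G}|g(x)|$.
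\end{definition}

The set $G$ contains every $e_n^*$ and is closed under restrictions to intervals. By its definition, a signed sum of as many as $r(i,s)$ interval sums from $N_i$ has norm at most $2^s$. This is our version of the $c_0$-like estimate of \cite{MP}.

Let $\Gamma$ be the group of scalars of modulus one with rational real and imaginary parts. Consider the pairs consisting of an odd $j$ and a finite, possibly empty, sequence $(f_1,\dots,f_k)$ of finitely supported functionals with such rational coordinates. Fix an injection $\sigma$ from these pairs into the even integers such that $w=\sigma(j;f_1,\dots,f_k)$ always satisfies $m_w\ge n_j^2$. In particular $w>j$.

\begin{definition}
Let $(W_j)_{j\ge1}$ be the smallest family of sets which, with $K=\Gamma G\cup\bigcup_jW_j$, satisfies the following.
\begin{enumerate}
\item If $j$ is even, $0\le n\le n_j$ and $f_1<\dots<f_n$ are in $K$, then $m_j^{-1}\sum_{t\le n}f_t\in W_j$.
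\item If $j$ is odd, $f_1<\dots<f_{n_j}$ and $f_t\in W_{\sigma(j;f_1,\dots,f_{t-1})}$ for all $t$, then $\gamma m_j^{-1}I\sum_tf_t\in W_j$ for every $\gamma\in\Gamma$ and every interval $I$.
\end{enumerate}
From now on, $X$ is the completion of $c_{00}$ under the norm $\norm x=\sup_{f\in K}|f(x)|$.
\end{definition}

By induction, each $W_j$ is closed under multiplication by $\Gamma$ and under restrictions to intervals, and all elements of $K$ have coordinates of modulus at most one. So $(e_n)$ is a normalized bimonotone basis of $X$. Every $f\in W_j$ has the form
\begin{equation}\label{form}
f=\frac1{m_j}\sum_{t=1}^nf_t,\qquad n\le n_j,\quad f_1<\dots<f_n\ \text{ in }K,
\end{equation}
and thus $\norm f_\infty\le1/m_j$. Since $\Gamma$ is dense in the scalars of modulus one, we also have
\begin{equation}\label{lower}
\Big\lVert\sum_{t=1}^nx_t\Big\rVert\ge\frac1{m_j}\sum_{t=1}^n\norm{x_t}
\qquad\text{for even }j,\ n\le n_j,\ x_1<\dots<x_n.
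\end{equation}
It follows that no block sequence is equivalent to the basis of $c_0$, so $X$ does not contain $c_0$.

The next lemma cuts the tree-analysis of a functional at a prescribed scale.

\begin{lemma}\label{cut}
Let $f\in K$ and $j\ge1$. Then $f=\sum_{t=1}^Mc_th_t$, where $M\le n_j/m_j^2$, $0<c_t\le1$ and $h_1<\dots<h_M$ are in $K$, and for each $t$
\[
h_t\in\Gamma G\cup\bigcup_{i\ge j}W_i\qquad\text{or}\qquad c_t\le m_j^{-2}.
\]
If $f\in W_i$ with $i<j$, we can also have $c_t\le1/m_i$ for all $t$.
\end{lemma}

\begin{proof}
Start with the single term $f$ and repeat the following $m_j$ times: expand by \eqref{form} every term whose functional belongs to some $W_i$ with $i<j$. This produces at most $n_{j-1}^{m_j}=n_j/m_j^2$ terms. A final term whose functional is outside the displayed union results from $m_j$ expansions, so its coefficient is at most $4^{-m_j}\le m_j^{-2}$. For the last assertion, use the given $i$ in the first expansion.
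\end{proof}

\begin{lemma}\label{small}
For every $\e>0$, every block subspace $Y$ of $X$ contains a block subspace on which $\norm y_G\le\e\norm y$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the closure of $G$ in $[-1,1]^{\N}$. Consider a convergent sequence in $G$. If its indices $i$ or $s$ are unbounded, the limit is zero. Otherwise the limit is of the form $2^{-s}\lambda^{[i]}$, where $\lambda$ is a signed sum of indicators of finitely many intervals, possibly infinite. So $\Omega$ is countable and compact, and $(c_{00},\norm\cdot_G)$ embeds isometrically into $C(\Omega)$.

As $X$ does not contain $c_0$, Fact~\ref{ps} shows that $\norm\cdot$ and $\norm\cdot_G$ are not equivalent on any block subspace. We can therefore find a normalized block sequence $(y_n)$ in $Y$ with $\norm{y_n}_G\le\e2^{-n}$. By bimonotonicity, its span is as required.
\end{proof}

\section{Rapidly increasing averages and their norm}

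In this section we show that $X$ is HI. The argument follows the usual pattern \cite{GM,AAT}. We give it in full because Lemma~\ref{cut} makes it short and it applies to both scalar fields.

Call $x$ \emph{$N$-flat} if $\norm x=1$ and $\sum_{t\le N}\norm{I_tx}\le4$ for all intervals $I_1<\dots<I_N$.

\begin{lemma}\label{flat}
Every block subspace contains an $N$-flat vector, for every $N\ge2$.
\end{lemma}

\begin{proof}
Suppose that the subspace contains $x_1<\dots<x_N$ with $\norm{\sum_kx_k}=1$ and $\max_k\norm{x_k}\le2/N$. Then $\sum_kx_k$ is $N$-flat, because there are fewer than $2N$ pairs $(t,k)$ such that $I_t$ meets the range of $x_k$.

Otherwise $\norm{\sum_kx_k}\le\frac N2\max_k\norm{x_k}$ for all $x_1<\dots<x_N$ in the subspace. By iteration, a sum of $N^{m_j}$ successive normalized vectors of the subspace has norm at most $(N/2)^{m_j}$. For even $j$ with $n_{j-1}\ge N$, \eqref{lower} then gives $2^{m_j}\le m_j$, which is false.
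\end{proof}

\begin{lemma}\label{basic}
Let $x_1<\dots<x_{n_j}$ with $\norm{x_k}\le C$. Assume that
\[
\Big|h\Big(\sum_{k\in A}x_k\Big)\Big|\le a+b\,\#A
\]
for all $h\in\Gamma G\cup\bigcup_{i\ge j}W_i$ and all intervals $A\subset\{1,\dots,n_j\}$. Then for every $f\in K$
\[
\Big|f\Big(\sum_kx_k\Big)\Big|\le(2C+a)\frac{n_j}{m_j^2}+c\,b\,n_j ,
\]
where $c=1$ in general, and $c=1/m_i$ if $f\in W_i$ with $i<j$.
\end{lemma}

\begin{proof}
Write $f=\sum_{t\le M}c_th_t$ as in Lemma~\ref{cut}, with $c_t\le c$. At most $M$ of the $x_k$ have a range meeting the ranges of two or more $h_t$. They contribute at most $CM$. Let $A_t$ be the set of those $k$ for which the range of $x_k$ meets the range of $h_t$ and no other. The $A_t$ are disjoint intervals. The terms with $c_t\le m_j^{-2}$ contribute at most $Cn_j/m_j^2$ on their sets $A_t$. The remaining terms contribute at most $aM+cbn_j$. As $M\le n_j/m_j^2$, the estimate follows.
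\end{proof}

\begin{lemma}\label{exact}
Let $Y$ be a block subspace, $j$ an even integer and $\e>0$. There are $u\in Y$ and $f\in W_j$, supported in the range of $u$, such that
\[
f(u)=1,\qquad \norm u\le10,\qquad \norm u_G\le\e,
\]
and $|h(u)|\le16/m_{\min(i,j)}$ for all $h\in W_i$ with $i\ne j$.
\end{lemma}

\begin{proof}
By Lemma~\ref{small} we may assume that $\norm y_G\le\min(\e/10,1/n_j)\norm y$ on $Y$. Choose inductively integers $j_1<\dots<j_{n_j}$ and vectors $x_1<\dots<x_{n_j}$ in $Y$ such that $x_k$ is $n_{j_k}$-flat and $m_{j_k}\ge\norm{x_1+\dots+x_{k-1}}_{\ell_1}$.

Let $h\in W_i$, and let $k_0$ be the largest index with $j_{k_0}<i$, or $k_0=0$ if there is none. For $k>k_0$, flatness and \eqref{form} give $|h(x_k)|\le4/m_i$. The vector $x_{k_0}$ contributes at most $1$. So do all the earlier vectors together, since $\norm h_\infty\le1/m_i$. Therefore, for every set $A$ of indices,
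\begin{equation}\label{ris}
\Big|h\Big(\sum_{k\in A}x_k\Big)\Big|\le2+\frac{4\,\#A}{m_i}.
\end{equation}
For $h\in\Gamma G$ the left-hand side is at most $1$. So Lemma~\ref{basic} applies with $C=1$, $a=2$ and $b=4/m_j$.

Put $u_0=\frac{m_j}{n_j}\sum_kx_k$. We obtain $\norm{u_0}\le5$, and $|h(u_0)|\le8/m_i$ for $h\in W_i$ with $i<j$. For $h\in W_i$ with $i>j$, \eqref{ris} gives
\[
|h(u_0)|\le\frac{2m_j}{n_j}+\frac{4m_j}{m_i}\le\frac6{m_j}.
\]
Choose $f_k\in K$, supported in the range of $x_k$, with $\operatorname{Re}f_k(x_k)\ge1/2$. Then $f=m_j^{-1}\sum_kf_k\in W_j$ and $|f(u_0)|\ge1/2$. Take $u=u_0/f(u_0)$.
\end{proof}

\begin{proposition}\label{HI}
The space $X$ is hereditarily indecomposable.
\end{proposition}

\begin{proof}
Let $Y,Z$ be block subspaces and let $j$ be odd. By Lemma~\ref{exact} with $\e=1/n_j$, choose $u_1<\dots<u_{n_j}$, alternately in $Y$ and $Z$, with associated functionals
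\[
f_k\in W_{w_k},\qquad w_k=\sigma(j;f_1,\dots,f_{k-1}).
\]
Then $m_j^{-1}\sum_kf_k\in W_j$, so $\norm{\sum_ku_k}\ge n_j/m_j$. We apply Lemma~\ref{basic} to $x_k=(-1)^ku_k$. Let $A$ be an interval of indices and $x=\sum_{k\in A}x_k$.

\emph{Case 1: $h\in\Gamma G$.} Then $|h(x)|\le1$.

\emph{Case 2: $h\in W_i$ with $i>j$.} At most one $w_k$ equals $i$, and all $w_k$ exceed $j$. Hence $|h(x)|\le10+16\,\#A/m_j^2$.

\emph{Case 3: $h\in W_j$.} Write $h=\gamma m_j^{-1}I\sum_tg_t$ with $g_t\in W_{w_t'}$ and $w_t'=\sigma(j;g_1,\dots,g_{t-1})$. Let $t_0$ be the first index with $g_{t_0}\ne f_{t_0}$, or $t_0=n_j+1$ if there is none. The terms with $t<t_0$ give
\[
\sum_{k\in A,\ k<t_0}(-1)^k(If_k)(u_k).
\]
Apart from at most two terms, each of modulus at most $10$, this is an alternating sum of ones. So its modulus is at most $21$. For $t\ge t_0$, injectivity of $\sigma$ gives $w_t'\ne w_k$ unless $t=k=t_0$. That pair contributes at most $10$. Each of the other pairs $(t,k)$ contributes at most $16/n_j^2$, and there are at most $n_j^2$ of them. Thus $|h(x)|\le47/m_j\le12$.

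Lemma~\ref{basic}, with $C=10$, $a=12$ and $b=16/m_j^2$, now yields
\[
\Big\lVert\sum_k(-1)^ku_k\Big\rVert\le48\,\frac{n_j}{m_j^2}\le\frac{48}{m_j}\Big\lVert\sum_ku_k\Big\rVert .
\]
Since $j$ can be arbitrarily large, $X$ is HI.
\end{proof}

\section{Construction of the operator}

Define $U_i$ on $c_{00}$ by
\[
U_ix=\sum_{k}e^*_{\nu(i+1,k)}(x)\,e_{\nu(i,k)},\qquad i\ge1.
\]
We estimate it by the method of \cite{MP}. The coefficients of a norming functional on $N_i$ are split according to their size, and each part is matched with one scale of the ground set on $N_{i+1}$.

\begin{proposition}\label{ladder}
We have $\norm{U_ix}\le20\norm x_G$ for all $x\in c_{00}$. The operators $U_i$ extend to strictly singular operators which form a ladder on $X$.
\end{proposition}

\begin{proof}
Let $f\in K$ and put $\lambda(k)=f(e_{\nu(i,k)})$. Then $f(U_ix)=\lambda^{[i+1]}(x)$.

For $s\ge0$, write $f=\sum_tc_th_t$ as in Lemma~\ref{cut} with $j=s+1$. Keep the terms with $h_t\in\Gamma G_{i,s'}$ for some $s'\le2s$, and write their sum as $\lambda_s^{[i]}$. The terms are successive and there are at most $n_{s+1}$ of them. So $\lambda_s$ is a step sequence of order $n_{s+1}r(i,2s)$, and $\norm{\lambda_s}_\infty\le1$. Every other term either vanishes on $N_i$ or has all coordinates of modulus at most $\max(2^{-2s-1},1/m_{s+1})\le4^{-s}$. Hence
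\[
\norm{\lambda-\lambda_s}_\infty\le4^{-s}.
\]

Put $\lambda_{-1}=0$ and $\mu_s=\lambda_s-\lambda_{s-1}$. Then $\lambda=\sum_{s\ge0}\mu_s$ pointwise and $\norm{\mu_s}_\infty\le5\cdot4^{-s}$. The difference of step sequences of orders $r$ and $r'$ has order $2(r+r')$. So, by \eqref{r}, $\mu_s$ is a step sequence of order $r(i+1,s)$. Let $(I_l)$ be its intervals, and put $\alpha_l=(\mathbf 1_{I_l})^{[i+1]}(x)$. Choosing signs in the definition of $G_{i+1,s}$, we get
\[
\sum_l|\alpha_l|\le\sum_l|\operatorname{Re}\alpha_l|+\sum_l|\operatorname{Im}\alpha_l|\le2\cdot2^s\norm x_G.
\]
Therefore
\[
|f(U_ix)|\le\sum_{s\ge0}|\mu_s^{[i+1]}(x)|\le\sum_{s\ge0}5\cdot4^{-s}\cdot2^{s+1}\norm x_G=20\norm x_G .
\]
Thus $U_i$ extends to an operator on $X$. By Lemma~\ref{small} it is not an isomorphism on any block subspace, so it is strictly singular.

The operator $U_j$ takes values supported in $N_j$, while $U_i$ depends only on the coordinates in $N_{i+1}$. This gives (L1). For (L2), note that
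\[
U_i\cdots U_{i+p}\,e_{\nu(i+p+1,k)}=e_{\nu(i,k)},\qquad k\in\N.
\]
The sequence $(e_{\nu(i,k)})_k$ tends to zero coordinatewise. On the other hand, $\sum_ke^*_{\nu(i,k)}$ is a pointwise limit of elements of $G_{i,0}$. So it is a bounded functional on $X$, and it equals $1$ on every term of this sequence. Hence the sequence has no weakly convergent subsequence, and $U_i\cdots U_{i+p}$ is not weakly compact.
\end{proof}

\begin{theorem}\label{main}
Over the real or the complex field, there is a hereditarily indecomposable Banach space with a basis which admits a strictly singular quasinilpotent operator with no non-trivial closed invariant subspace.
\end{theorem}

\begin{proof}
The space $X$ is HI by Proposition~\ref{HI}. By Proposition~\ref{ladder} and Theorem~\ref{criterion} it admits a transitive quasinilpotent operator in the closed ideal generated by the $U_i$ and the finite rank operators. This ideal consists of strictly singular operators.
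\end{proof}

\begin{remark}
The coding $\sigma$ plays no role in the proof that $(U_i)$ is a ladder. Let $K'$ be the smallest set containing $\Gamma G$ and closed under all the operations \eqref{form}. Lemma~\ref{cut} holds for $K'$ as well. Hence every norming set $D$ with $G\subset D\subset K'$ defines a space on which $(U_i)$ is a ladder, and all these spaces admit transitive quasinilpotent operators.
\end{remark}

\begin{remark}
A space with a ladder is not reflexive, and this is used in an essential way in \eqref{null}. There a bounded sequence of functionals tends to zero on $X$ while staying equal to $1$ on a vector of $X^{**}$. So our method does not reach the Gowers--Maurey space, and we do not know whether that space admits a transitive operator. In view of \cite{AM1}, we also ask the following.

Is there an HI space each of whose infinite-dimensional closed subspaces admits an operator without non-trivial closed invariant subspaces?
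\end{remark}

\end{document}
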